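\documentclass{amsart}
\usepackage{amsmath,amssymb,mathrsfs,enumerate}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}

\newcommand{\Br}{\operatorname{Br}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Frac}{\operatorname{Frac}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\per}{\operatorname{per}}
\newcommand{\dlog}{d\log}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\FF}{\mathbb F}
\newcommand{\XX}{\mathscr X}
\newcommand{\Xan}{X^{\rm an}}
\newcommand{\m}{\mathfrak m}
\newcommand{\e}{\mathbf e}
\newcommand{\cG}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}

\begin{document}

\title[The wild Brauer group of a $p$-adic curve]{Cyclicity and indecomposability in the wild Brauer group of a $p$-adic curve}
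\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Brauer group, $p$-adic curves, cyclic algebras, wild ramification}

\begin{abstract}
Let $F$ be the function field of a $p$-adic curve $X$. We prove that every division algebra of degree $p$ over $F$ is cyclic, and that every class of period $p$ is a sum of two cyclic classes. If $X$ has good reduction and genus $g$, all classes in $\Br(X)[n]$ are $\ZZ/n$-cyclic provided $p\ge 2g$ and $p^2\nmid n$, and neither condition can be dropped. Finally, for arbitrary $X$, indecomposable division algebras over $F$ of period $p^r$ and index $p^s$ exist if and only if $r\le s\le 2r-1$.
\end{abstract}

\maketitle

\section{Introduction}

Fix a prime $p$, a finite extension $K$ of $\QQ_p$, and a \textbf{$p$-adic curve} $X$, that is, a smooth projective geometrically connected curve over $K$. Put $F=K(X)$. A class in $\Br(F)[n]$ is \textbf{$\ZZ/n$-cyclic} if it has the form $\chi\cup a$ with $\chi\in H^1(F,\ZZ/n)$ and $a\in F^\times$. A division algebra is \textbf{indecomposable} if it is not a tensor product of two nontrivial ones. We study both notions in the $p$-primary part of $\Br(F)$.

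Away from $p$ a great deal is known. Saltman proved that the index divides the square of the period \cite{Sal97}, and that division algebras of prime degree $\ell\neq p$ are cyclic \cite{Sal07}. Every class of period $n$ prime to $p$ is a sum of two $\ZZ/n$-cyclic classes \cite{BMT2}, and there are indecomposable algebras of period $\ell^r$ and index $\ell^s$ for $r\le s\le 2r-1$ \cite{BMT,BT}. At $p$, Parimala and Suresh extended the period-index bound \cite{PS}. To our knowledge, cyclicity in degree $p$ was known only for the primes where it holds over every field: $p=2$, $p=3$ (Wedderburn), and $p=5$ (Belmans and Van den Bergh \cite{BVdB}).

Our starting point is Tengan's paper \cite{Ten}. It shows that all classes in $\Br(X)[n]$ are $\ZZ/n$-cyclic when $X$ has good reduction and $p\nmid n$. It also constructs indecomposable algebras of period $p^2$ and index $p^3$ when $X$ has good reduction, $p$ is odd and $\mu_{p^2}\subset K$. We improve both results by first treating all wild classes of period $p$.

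Theorem~\ref{thm:main} says that \emph{every division algebra of degree $p$ over $F$ is cyclic, and every class in $\Br(F)[p]$ is a sum of two $\ZZ/p$-cyclic classes}. Nothing is assumed about $p$, the reduction of $X$, or roots of unity. Theorem~\ref{thm:index} says that the index of any $p$-primary class is attained at a discrete valuation; the prime-to-$p$ prototype is due to Reddy and Suresh \cite{RS}. We also get that period equals index for $p$-primary classes over $FK^{\rm nr}$ (corollary~\ref{cor:nr}). A partial result of this kind in equal characteristic is in \cite{Zhao}.

For good reduction and genus $g$, theorem~\ref{thm:good} extends Tengan's cyclicity theorem to all $n$ with $p^2\nmid n$, provided $p\ge 2g$. One might hope to remove the condition $p\nmid n$ altogether, but this is false. Whenever $p<2g$ there are examples of period $p$ and index $p^2$ (theorem~\ref{thm:sharp1}). For odd $p$, cyclicity fails for $n=p^2$ already on elliptic curves over $\QQ_p$ (theorem~\ref{thm:sharp2}). Lastly, theorem~\ref{thm:indec} determines, for every $X$, the exact set of $p$-power periods and indices of indecomposable algebras. We do not decide whether two $\ZZ/n$-cyclic classes always suffice when $p^2\mid n$.

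The method is to write a class as a symbol near each point of the Berkovich curve, and then to glue the symbols. Gluing rests on a chain lemma, in the sense of Rost \cite{Rost}, which we prove at points of type~3. The use of these points for patching is due to Mehmeti \cite{Meh}, following \cite{HHK}. The local analysis uses the Bloch--Kato filtration \cite{BK}, and our leading forms are a version of Kato's refined Swan conductor \cite{K89}. At divisorial points it is close to \cite{K79}. The blow-up argument is modelled on Kato's for characters \cite{K94}.

\section{Notation and setup}

Throughout the paper,
\begin{itemize}
\item $R$, $\pi$ and $k$ are the ring of integers, a uniformizer and the residue field of $K$;
\item $\zeta$ is a primitive $p$-th root of unity, $\lambda=\zeta-1$ and $F'=F(\zeta)$;
\item $\Xan$ is the Berkovich curve of $X$, a compact Hausdorff space;
\item ``cyclic'' with no qualification means $\ZZ/p$-cyclic.
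\end{itemize}
The points of $\Xan$ are the closed points of $X$ and the real valuations of $F$ extending that of $K$. Such a valuation is \textbf{divisorial} if its residue field is a global function field (it is then discrete). It is \textbf{irrational} if its value group has rational rank two, and is a \textbf{limit point} otherwise. We write $F_v$ for the henselization at $v\in\Xan$, and $\alpha_v$ for the restriction of $\alpha\in\Br(F)$. Passing to the completion changes neither Galois cohomology nor indices.

A Brauer class over a henselian valued field is \textbf{tame} if an unramified extension splits it, and \textbf{wild} otherwise. Borrowing a word from \cite{Sal07}, we call $v$ \textbf{hot} for $\alpha\in\Br(F)[p]$ if $\alpha_v$ is not cyclic.

\section{Some auxiliary facts}

\subsection{Quoted results}
We use the following standard facts.
\begin{enumerate}[(A)]
\item Over a field containing $\zeta$, the $p$-torsion of the Brauer group is generated by symbols. If $D$ has degree $p$, then $[D]\cup a=0$ in $H^3$ if and only if $a$ is a reduced norm of $D$ \cite{MS}.
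\item Over a henselian discretely valued field with uniformizer $\varpi$, a tame class is uniquely $\beta+\chi\cup\varpi$, with $\beta$ and $\chi$ coming from the residue field. Its index is $|\chi|\cdot\ind\beta_\chi$, where $\beta_\chi$ is the restriction of $\beta$ to the extension defined by $\chi$ \cite[Theorem 5.15]{JW}.
\item Evaluation at closed points identifies $\Br(X)$ with the group of finite order characters of $\Pic(X)$. A class in $\Br(F)$ that vanishes over $F_v$ for all closed points $v$ is zero (\cite{Lic}; see \cite[\S3.2]{Ten}).
\item For $\alpha\in\Br(F)$, $\ind\alpha$ is the least common multiple of the $\ind\alpha_v$, $v\in\Xan$. This is the local-global principle of \cite{Meh} for varieties with a strongly transitive action of a connected rational group, applied to generalized Severi--Brauer varieties.
\item If a valuation dominates a two-dimensional regular local ring with the same fraction field, and the residue extension is algebraic, then its ring is the union of the successive quadratic transforms along it \cite{Abh}.
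\item If a finite extension of $F$ embeds in $F_v$, it embeds in $F_w$ for all $w$ near $v$ \cite[\S3.4]{Ber}. Divisorial points are dense in $\Xan$. Every point has a basis of open neighbourhoods whose boundaries are finite sets of irrational points \cite[\S2]{Meh}.
\end{enumerate}
By (F), an equality of classes over $F_v$ persists near $v$.

Consider a class of period $p$ as in (B). If the residue field is local (or the henselization of a global field), the class is cyclic: $\beta$ is cyclic, and any nonzero $\chi$ splits it. So closed points are never hot. If the residue field is global, $\beta$ is again cyclic, and the class is cyclic unless its index is $p^2$.

\begin{lemma}\label{lem:glue}
Let $M$ be $\ZZ/p$ or $\mu_p$. Let $Z$ be a finite set of irrational points, and partition $\Xan\smallsetminus Z$ into open sets $O_1,\dots,O_N$. Suppose that classes $\xi_i\in H^1(F,M)$ satisfy $\xi_i=\xi_j$ over $F_z$ whenever $z\in Z\cap\overline O_i\cap\overline O_j$. Then some $\xi\in H^1(F,M)$ equals $\xi_i$ over $F_v$ for all $i$ and all $v\in\overline O_i$.
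\end{lemma}

\begin{proof}
Let $Y_i\to X$ be the branched $M$-cover defined by $\xi_i$. Choose disjoint open neighbourhoods $N_z$ of the points of $Z$, meeting only those $O_i$ with $z\in\overline O_i$. By (F) we may take them so small that the corresponding $Y_i^{\rm an}$ are all isomorphic over $N_z$. The open cover $\{O_i\}\cup\{N_z\}$ has no triple overlaps. So these covers glue to a finite $M$-cover of $\Xan$, which is algebraic by GAGA.
\end{proof}

\subsection{Symbols and pairs}
Let $L\ni\zeta$ be a field with an action of a group $G$ that is faithful on $\mu_p$, through $\varepsilon\colon G\to\FF_p^\times$. The main case is $L=F_v(\zeta)$ and $G=\Gal(L/F_v)$. Put $V=L^\times/L^{\times p}$, and write $(b,a)\in\Br(L)[p]$ for the symbol.

Let $\e_0,\e_1\in\ZZ[G]$ lift the idempotents of $\FF_p[G]$ attached to the trivial character and to $\varepsilon$. Restriction identifies $H^1(L^G,\mu_p)$, $H^1(L^G,\ZZ/p)$ and $\Br(L^G)[p]$ with $V_0=\e_0V$, $V_1=\e_1V$ and $\Br(L)[p]^G$. A \textbf{pair} is an element $(b;a)\in V_1\times V_0$. Thus the cyclic classes over $L^G$ are the symbols of pairs. Since $\sigma(b,a)=\varepsilon(\sigma)^{-1}(\sigma b,\sigma a)$, for a pair $(b;a)$ and any $u\in L^\times$ we have
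\begin{equation}\label{eq:proj}
\e_0(u,a)=(\e_1u,a),\qquad \e_0(b,u)=(b,\e_0u).
\end{equation}
The Steinberg relation for $-f(1+g)$ gives
\begin{equation}\label{eq:st}
(1+f,1+g)=-\Bigl(1+\frac{fg}{1+f},\,-f(1+g)\Bigr).
\end{equation}

\begin{lemma}\label{lem:absorb}
Let $(b;a)$ be a pair. Let $\cU_i,\cU_i'\subset L^\times$ and $\cW_i\subset\Br(L)[p]$, for $i\ge1$, be decreasing chains of $G$-stable subgroups, with $\cW_i=0$ for large $i$. Suppose that
\[
(\cU_i,\cU_1')+(\cU_1,\cU_i')\subset\cW_{i+1},\qquad
\cW_i\subset(\cU_i,a)+(b,\cU_i')+\cW_{i+1}.
\]
Then every $G$-invariant $\alpha\in(b,a)+\cW_1$ is the symbol of a pair.
\end{lemma}

\begin{proof}
Suppose $\alpha-(b_i,a_i)\in\cW_i$ for a pair with $b_i\in b\,\cU_1$ and $a_i\in a\,\cU_1'$. Write this difference as $(u,a)+(b,u')$ modulo $\cW_{i+1}$, with $u\in\cU_i$ and $u'\in\cU_i'$. It is invariant, so by \eqref{eq:proj} we may replace $u,u'$ by $\e_1u,\e_0u'$. Then $\alpha-(b_iu,a_iu')\in\cW_{i+1}$, and we continue.
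\end{proof}

\subsection{Charts}
Let $v$ be an irrational or limit point, and $L=F_v(\zeta)$. Take a regular proper model of $F'$ on which $\Gal(F'/F)$ acts, and repeatedly blow up the centre of the valuation. By (E), the henselized local rings at the centres form an increasing sequence of $G$-stable rings with union $\cO_L$.

After discarding the first few, each such ring $A$ has regular parameters $x,y$ with $p$ equal to a unit times $x^e$ or $x^ey^{e'}$, where $e,e'>0$. We call $A$ a \textbf{smooth} or \textbf{nodal chart} accordingly. We write $\m$ for its maximal ideal, $k_A$ for its finite residue field, and $B=A[1/p]$. Any finite subset of $L^\times$ lies in $B^\times$ for all large charts.

While $v(x)\ne v(y)$, blowing up replaces $(x,y)$ by $(x,y/x)$ or $(x/y,y)$. If $v(x)/v(y)=r/s$ in lowest terms, Euclid's algorithm therefore leads to a smooth chart $A_1$, with first parameter $x_1$, in which
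\begin{equation}\label{eq:toric}
x=x_1^rz^i,\qquad y=x_1^sz^j,\qquad rj-si=1,\qquad z=y^r/x^s\in A_1^\times .
\end{equation}
Here $A_1/x_1$ is the henselization of $k_A[z]$ at a maximal ideal not containing $z$.

So a limit point has arbitrarily large smooth charts. At an irrational point all large charts are nodal, because $v(B^\times)\subset\QQ v(p)$ for a smooth chart. They have the same residue field as $L$, and $v(x),v(y)$ is a basis of the value group.

\section{Divisorial and limit points}\label{sec:discrete}

In this section $A$ is either $\cO_L$ for a divisorial point, with uniformizer $x$, or the henselization of a model at a closed point with regular parameters $x,y$ and $p\in x^eA^\times$. In both cases $\zeta\in A$ and $G$ acts on $A$. Symbols are taken over $\Frac A$. The ring $\bar A=A/x$ has a $p$-basis with one element.

Put $\cG=\bigoplus_{m\in\ZZ}x^mA/x^{m+1}A=\bar A[x^{\pm1}]$, and let $\Omega^q=\bigoplus_m\Omega^q_m$ be its graded modules of differentials. Let $T$ be the $x$-adic valuation of $\lambda^p$, a multiple of $p$. Define
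\[
U_0=A[1/p]^\times,\qquad U_m=1+x^mA\quad(m\ge1),\qquad W_m=(U_m,U_0).
\]
Elements of $U_T$ define unramified extensions, and those of $U_{T+1}$ are $p$-th powers. For $c\in U_j$ define $\delta_jc\in\Omega^1_j$ by $\delta_0c=\dlog c$, and $\delta_jc=d(c-1)$ if $j\ge1$.

\begin{lemma}\label{lem:graded}
\begin{enumerate}[(i)]
\item For $m\ge1$ we have $(U_m,U_j)\subset W_{m+j}$. There are surjections $\rho\colon\Omega^1_m\to W_m/W_{m+1}$, killing exact forms, such that $(1+g,c)\equiv\rho(g\,\delta_jc)$ modulo $W_{m+j+1}$ for $g\in x^mA$ and $c\in U_j$.
\item $W_0=(A^\times,x)+W_1$.
\item For $0\le m<T$ there is an injection $\Theta\colon W_m/W_{m+1}\to\Omega^2_m$ with $\Theta(b,a)=\delta_mb\wedge\dlog a$ for $b\in U_m$ and $a\in U_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The group $U_m$ is generated by the elements $1+x^mf$ with $f\in A^\times$, so \eqref{eq:st} gives the inclusion. Hence $(1+x^mf,c)$ modulo $W_{m+1}$ is biadditive in $\bar f\in\bar A$ and $\bar c\in\bar A^\times x^\ZZ$. For units $f$, the class $(1+x^mf,f)=-(1+x^mf,-x^m)$ is additive in $\bar f$. Now $\Omega^1_{\bar A}$ is the quotient of $\bar A\otimes\bar A^\times$ by the relations making $f\mapsto f\otimes f$ additive on units (cf.\ \cite[\S4]{BK}). So $g\,\dlog c\mapsto(1+g,c)$ defines $\rho$.

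For $g\in x^mA^\times$ it sends $dg$ to $(1+g,-1)$, which lies in $W_{m+1}$. For such $g$ and $j\ge1$, \eqref{eq:st} gives $(1+g,1+g')\equiv-\rho(g'dg)=\rho(g\,dg')$. General $g$ follow by additivity.

(ii) The group $A^\times$ is generated by units $u$ such that $\bar u$ is a $p$-basis. Any unit $u'$ is congruent modulo $x$ to some $\sum c_i^pu^i$, hence to the norm of $\sum c_iu^{i/p}$. So $(u',u)\in W_1$.

(iii) For a henselian discrete valuation ring, $\Theta$ is well defined by the computation of the graded pieces of $K_2/p$ in \cite[\S\S4--5]{BK}. The two-dimensional case follows by passing to the henselization of $A_{(x)}$. For injectivity when $m\geq1$, note that $\Theta\rho=d$. By Cartier's theorem, a closed form is a sum of exact forms and forms $g^p\dlog c$. These are killed by $\rho$, since $1+g^p\in(1+g)^pU_{m+1}$ for $m<T$. For $m=0$ use (ii): if $\dlog\bar u=0$ then $\bar u$ is a $p$-th power.
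\end{proof}

The \textbf{level} of $\alpha\in W_0$ is the largest $m\le T$ with $\alpha\in W_m$. If $m<T$, we call $\Theta(\alpha)\neq0$ the \textbf{leading form}. It is fixed by $\e_1$ when $\alpha$ is $G$-invariant. We write $\nu(\alpha)$ for its order of vanishing along $y=0$, and put $\nu(\alpha)=0$ if $\bar A$ is a field.

\begin{proposition}\label{prop:small}
A $G$-invariant class $\alpha\in W_0$ of level $m<T$ with $\nu=\nu(\alpha)\le p-2$ is the symbol of a pair.
\end{proposition}

\begin{proof}
Write $\Theta=\Theta(\alpha)$ and $a_0=\prod_{\sigma\in G}\sigma x$. The valuation $|G|$ of $a_0$ is prime to $p$. We first find $b\in U_m$, and $a\in U_0$ with class in $V_0$, such that $\Theta=\delta_mb\wedge\dlog a$.

If $m=0$, take $a=a_0$ and use lemma~\ref{lem:graded}(ii). If $p\mid m>0$, exact forms of degree $m$ have the shape $x^mdf\wedge\dlog x$, so $a=a_0$ works again. If $p\nmid m$ and $\bar A$ is a field, take for $a$ an invariant unit whose residue is a $p$-basis.

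There remains the case $p\nmid m$ and $\dim A=2$. As $p\nmid\nu+1$, there is $g_0=cx^my^{\nu+1}$, with $c\in k_A$, such that $\Theta_0=dg_0\wedge\dlog a_0$ is congruent to $\Theta$ modulo $y^{\nu+1}$. Replace $g_0$ by $\e_1g_0$. Then $\Theta=u\Theta_0$ for an invariant $u\in\bar A^\times$. Choose $i$ with $im\equiv|G|\pmod p$. Since
\[
(i\,dg_0-g_0\,\dlog a_0)\wedge\dlog u=(im-|G|)\,g_0\,\dlog x\wedge\dlog u=0,
\]
we get $d(g_0u)\wedge\dlog(a_0u^i)=\Theta$. Lift $a_0u^i$ to an invariant element $a$, and $1+g_0u$ to $b$.

Replacing $b$ by $\e_1b$, we obtain a pair with $\alpha-(b,a)\in W_{m+1}$. We claim that
\[
\Omega^1_{m+i}=\cG_{m+i}\,\dlog a+\cG_i\,\delta_mb+d\,\cG_{m+i}\qquad(i\ge1).
\]
If $\bar A$ is a field, $\delta_mb$ and $\dlog a$ form a basis of $\Omega^1$. Otherwise $a$ has valuation prime to $p$, so $\Omega^1/\cG\,\dlog a=\cG\,dy$. In this quotient $\delta_mb$ is a unit times $x^my^\nu dy$. For $0\le j<\nu$, the form $d(cx^{m+i}y^{j+1})$ has lowest term $(j+1)cx^{m+i}y^jdy$, and $p\nmid j+1$. This proves the claim.

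Lemma~\ref{lem:absorb} now applies with $\cU_i=U_{m+i}$, $\cU_i'=U_i$ and $\cW_i=W_{m+i}$.
\end{proof}

\begin{corollary}\label{cor:div}
Let $v$ be divisorial. Wild classes in $\Br(F_v)[p]$ exist, and all of them are cyclic.
\end{corollary}

\begin{proof}
By (A), every class lies in $W_0$. Classes of level $T$ are tame. The others are wild, because leading forms survive unramified extensions, and they are cyclic by proposition~\ref{prop:small}. For an example take $(\e_1(1+\lambda^pt/\varpi),\varpi)$, where $\varpi$ is a uniformizer of $F_v$ and $t\in F_v$ is a unit whose residue is not a $p$-th power.
\end{proof}

Suppose now that $\dim A=2$. Modulo $p$-th powers, $U_T$ is generated by one element $\psi$, which defines the unramified extension of degree $p$. Units are norms from this extension, so $W_T$ is generated by $(\psi,x)$. Subtracting leading terms one at a time, we can write any $\alpha\in W_0$ as
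\begin{equation}\label{eq:normal}
\alpha=j(\psi,x)+\sum_{m\in M}\alpha_m,\qquad
\alpha_m=\begin{cases}(1+x^my^{\nu_m}u_m,\,1+y)&\text{if }p\nmid m,\\
(1+x^my^{\nu_m+1}u_m,\,x)&\text{if }p\mid m.\end{cases}
\end{equation}
Here $M\subset\{0,\dots,T-1\}$ and $u_m\in A^\times$. In the second case we may assume $p\nmid\nu_m+1$, after altering the first entry by a $p$-th power. If $M$ is nonempty, the level is $m_0=\min M$ and $\nu(\alpha)=\nu_{m_0}$.

\begin{proposition}\label{prop:limit}
Limit points are never hot.
\end{proposition}

\begin{proof}
Let $\alpha\in\Br(F)[p]$, and let $v$ be a limit point. By (A), $\alpha\in W_0$ for some smooth chart $A$. If the level is $T$, then $\alpha_v$ is split by an unramified extension of degree at most $p$, so it is cyclic. If $\nu(\alpha)=0$, apply proposition~\ref{prop:small}.

Otherwise pass to the chart $A_1$ of \eqref{eq:toric}, where $T$ becomes $rT$. By lemma~\ref{lem:graded}, over $A_1$ the term $\alpha_m$ of \eqref{eq:normal} lies in $W_{l_m}$, where $l_m=rm+s(\nu_m+1)$. If $l_m<rT$, its leading form is
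\[
c_mx^my^{\nu_m+1}\,\dlog x\wedge\dlog y,\qquad c_m\in k_A^\times .
\]
Let $l=\min l_m$. If $l\ge rT$, the new level is $rT$ and we are done.

If $l<rT$, the sum of these forms over the $m$ with $l_m=l$ is nonzero, since the monomials are distinct. So it is the new leading form. For these $m$ we have $0\le\nu_m\le\nu_{m_0}$. Also $\dlog x\wedge\dlog y=\dlog x_1\wedge\dlog z$ is a generator of $\Omega^2_0$. The new leading form is therefore a generator of $\Omega^2_l$ times a nonzero polynomial in $z$ of degree at most $\nu(\alpha)/r$.

Thus $\nu$ drops if $r>1$. If $r=1$, then $\nu$ does not increase, $T$ is unchanged, and the level increases. After finitely many steps we reach $\nu=0$ or the top level.
\end{proof}

\section{Irrational points}

Let $v$ be irrational, $L=F_v(\zeta)$, $\Gamma=v(L^\times)\cong\ZZ^2$ and $T=v(\lambda^p)\in p\Gamma$. For $\gamma\in\Gamma$ put $\langle\gamma\rangle=\ZZ\gamma+p\Gamma$. Call $b$ \textbf{unramified} if $v(1-b)\ge T$. Such elements form a subgroup of order $p$ in $V_1$. If $\psi$ generates it, then $(\psi,a)=0$ exactly when $v(a)\in p\Gamma$.

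Call $b$ \textbf{reduced} if $v(1-b)<T$ and $v(1-b)\notin p\Gamma$, and then put $\ell(b)=\max(0,v(1-b))$. In this case $E=L(b^{1/p})$ is totally ramified of degree $p$, and $1-b^{1/p}$ has norm $1-b$. So the values of norms from $E$ form the group $\langle v(1-b)\rangle$. Call $(b;a)$ \textbf{standard} if $b$ is reduced and $v(a)\notin\langle v(1-b)\rangle$. Its symbol is then nonzero over every unramified extension, hence wild.

For a nodal chart $A$, the set $S=v(A\smallsetminus0)$ consists of the nonnegative integral combinations of $v(x)$ and $v(y)$. It has finitely many elements below any bound, and this will make our processes stop. An element of $B^\times$ with value in $S$ lies in $A$.

Say that $f$ has the leading term of $g$ if $v(f-g)>v(g)$. The residue field is perfect. So if $s\in B^\times$ and $v(g)\equiv v(s)$ modulo $p\Gamma$, then $-c^ps$ has the leading term of $g$ for some $c\in B^\times$. If $0<v(g)<T$ and $v(g)\in p\Gamma$, the same is true of $c^p$, and of $(1+c)^p-1$, for some $c\in B^\times\cap\m$.

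Let $b$ be reduced and $h=1-b$. A chart is \textbf{adapted} to $b$ if $b,h\in B^\times$, and if $\m$ contains $h$ and $\lambda^p/h$ (when $\ell(b)>0$) or $1/b$ (when $\ell(b)=0$). All large charts are adapted. Put $h_0=h$ in the first case and $h_0=1$ in the second. The ideal $h_0A$ is $G$-stable.

\begin{proposition}\label{prop:irr}
Irrational points are never hot.
\end{proposition}

\begin{proof}
Let $\alpha\in\Br(F_v)[p]$. By (A), $\alpha\in(B^\times,B^\times)$ for some chart. For $\gamma\in S$ put $I_\gamma=\{g\in A:v(g)\ge\gamma\}$, and let $\gamma^+$ be the next element of $S$. Put $U_0=B^\times$, $U_\gamma=1+I_\gamma$ for $\gamma>0$, and $W_\gamma=(U_\gamma,B^\times)$. For $\gamma>0$, the group $U_\gamma$ is generated modulo $p$-th powers by elements $1+f$ with $f\in B^\times\cap I_\gamma$. So \eqref{eq:st} gives $(U_\gamma,U_{\gamma'})\subset W_{\gamma+\gamma'}$.

If $\alpha\in W_T$, then $\psi$ splits it. Otherwise take $\gamma<T$ maximal with $\alpha\in W_\gamma$. We claim that $\alpha\equiv(b,a)$ modulo $W_{\gamma^+}$, with $b\in U_\gamma$ and $a\in B^\times\cap F_v$.

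For $\gamma=0$, take for $b$ a power of $x$, and $a=\prod_\sigma\sigma y$. For $\gamma>0$ we have $\gamma\notin p\Gamma$, since otherwise $W_\gamma=W_{\gamma^+}$. Then the relation $(1+f,-f)=0$ shows that any $a$ with $v(a)\notin\langle\gamma\rangle$ will do. Replace $b$ by $\e_1b$, and if $\gamma=0$ multiply it by a $p$-th power so that $v(b)<0$. By maximality of $\gamma$, the pair $(b;a)$ is standard and $\ell(b)=\gamma$.

Pass to an adapted chart so large that $\alpha-(b,a)\in(1+h_0\m,B^\times)$. Let $\gamma_1<\gamma_2<\cdots$ be the positive elements of its set $S$, and put
\[
\cU_i=1+h_0I_{\gamma_i},\qquad \cU_i'=1+I_{\gamma_i},\qquad \cW_i=(\cU_i,B^\times).
\]
The first condition of lemma~\ref{lem:absorb} follows from \eqref{eq:st} as before. For the second, note that $B^\times$ is generated by $a$, $h$, $\cU_1'$ and $p$-th powers. Moreover, for $g\in I_{\gamma_i}$ we have $(1+h_0g,h)\equiv\pm(b,1+g)$ modulo $\cW_{i+1}$. This is \eqref{eq:st} if $\ell(b)>0$, and it follows from $h=-b(1-1/b)$ if $\ell(b)=0$. So lemma~\ref{lem:absorb} applies.
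\end{proof}

Two pairs are \textbf{linked} if they have the same symbol, and the same first or the same second entry. Let $\sim$ be the equivalence relation so generated. By \eqref{eq:proj} and the Steinberg relation,
\begin{equation}\label{eq:moves}
(b;a)\sim(b;\,a\,\e_0(1-b)^j),\qquad (b;a)\sim(b\,\e_1(1-c^pa^i);\,a)\quad(p\nmid i).
\end{equation}
For a standard pair, the first move can put $v(a)$ on any line of $\Gamma/p\Gamma$ other than $\langle v(1-b)\rangle$. Our goal is the following chain lemma.

\begin{theorem}\label{thm:chain}
Two pairs over $L$ with the same symbol are equivalent.
\end{theorem}

We need three lemmas.

\begin{lemma}\label{lem:reduce}
Every pair $(b;a)$ is linked to a pair $(b_1;a)$ in which $b_1$ is either unramified, or reduced with $v(1-b_1)\notin\langle v(a)\rangle$.
\end{lemma}

\begin{proof}
If $v(b)\notin\langle v(a)\rangle$, multiply $b$ by a $p$-th power so that $v(b)<0$. Otherwise multiply it by a power of $-a$ and a $p$-th power, and apply $\e_1$. This gives $b=1+g$ with $g\in\m$, in a chart with $a\in B^\times$.

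Suppose that $v(g)<T$ and $v(g)\in\langle v(a)\rangle$. Choose $n\in1+\m$, of the form $(1+c)^p$ or $1-c^pa^i$ with $p\nmid i$, such that $n-1$ has the leading term of $g$. Replace $b$ by $\e_1(b/n)$. This increases $v(g)$ within $S$, so the process stops.
\end{proof}

\begin{lemma}\label{lem:scale}
Let $(b;a)$ be standard, or let $b$ be unramified and $v(a)\notin p\Gamma$.
\begin{enumerate}[(i)]
\item For every $i$ prime to $p$, $(b;a)\sim(b_1;a_1)$ with $v(a_1)\equiv iv(a)$ modulo $p\Gamma$.
\item The class $(b,a)$ and any given tame class in $\Br(F_v)[p]$ are split by a common cyclic extension of $F_v$ of degree $p$.
\end{enumerate}
\end{lemma}

\begin{proof}
By proposition~\ref{prop:irr} the tame class in (ii) is cyclic. It is split by an unramified extension, which is cyclic, so it has the form $(\psi,a')$. It is split by $\psi$, and by any reduced $b_1$ with $v(a')\in\langle v(1-b_1)\rangle$.

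Suppose $v(1-b)>0$, and represent $a$ by an element of $F_v$. Since $v(F_v^\times)$ is dense in $\mathbb R$, we can choose $c\in F_v$ such that $f=\lambda^pc^pa$ satisfies $0<v(f)<\min(T,v(1-b))$. Put $b_1=b\,\e_1(1-f)$. For $\sigma\in G$, the element $\sigma f$ has the leading term of $\varepsilon(\sigma)f$. Hence $b_1$ is reduced, with $v(1-b_1)=v(f)\equiv v(a)$. Now $a_1=a\,\e_0(1-b_1)^{i-1}$ gives (i).

In (ii) we may assume that $(b;a)$ is standard and $v(a')\notin\langle v(1-b)\rangle$. Use \eqref{eq:moves} to arrange $v(a')\in\langle v(a)\rangle$, and then take $b_1$ as above.

Suppose $v(b)<0$. Since $b\in V_1$ and $G$ acts trivially on $\Gamma$, we have $G=1$. The moves $b\mapsto b(-a)^j$ and $a\mapsto a(-b)^j$ act on the basis $v(b),v(a)$ of $\Gamma/p\Gamma$ through all of ${\rm SL}_2(\FF_p)$. This gives both assertions.
\end{proof}

\begin{lemma}\label{lem:obstruct}
Let $b$ be reduced, $h=1-b$ and $v(a')\notin\langle v(h)\rangle$. Suppose that $(1+g,a')=(b,u)$.
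\begin{enumerate}[(i)]
\item If $1+g$ is unramified, it is a $p$-th power.
\item If $(1+g;a')$ is standard and $v(u-1)>0$, then $v(g)>\ell(b)$.
\item If $1+g$ is reduced and $v(g)>\ell(b)$, then $v(g)\notin\langle v(h)\rangle$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $E=L(b^{1/p})$. If (i) fails, $E$ splits $(\psi,a')$. Then $v(a')\in p\,v(E^\times)=\langle v(h)\rangle$, a contradiction.

If (ii) or (iii) fails, $(1+g;a')$ is standard. When $v(g)<0$ put $n=\psi$. When $v(g)>0$ put $n=1+\mu$, where $v(\mu)=T-v(g)$ and $1+g\mu$ is not a $p$-th power; this depends only on the leading term of $\mu$. By \eqref{eq:st}, the class $(1+g,a')\cup n\in H^3$ is a multiple of $(\psi,g)\cup a'$ by an integer prime to $p$. It is nonzero by (A), since reduced norms of $(\psi,g)$ have values in $\langle v(g)\rangle$. We get a contradiction by showing that $(b,u)\cup n=0$ for a suitable $n$.

(ii) If $v(g)<0$, use $(u,\psi)=0$. If $0<v(g)\le\ell(b)$, then \eqref{eq:st} writes $(b,u)$ as $(1+f,c)$ with $v(f)>\ell(b)$. Also $(1+f,1+\mu)=0$ by \eqref{eq:st}, since $v(f\mu)>T$.

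(iii) It suffices to find $n$ that is a norm from $E$. Put $z=1-b^{1/p}$. As $v(\mu)\in\langle v(h)\rangle$, there is $w=cz^j$, with $c\in L$, whose norm $c^ph^j$ has the leading term of $\mu$. Put $\eta=(T-\ell(b))/p$. Then $0<v(w)=(T-v(g))/p<\eta$.

Let $\tau$ generate $\Gal(E/L)$. We have $v(\tau z/z-1)=\eta$, and $1,z,\dots,z^{p-1}$ have distinct values modulo $\Gamma$. So $\tau-1$ raises values by at least $\eta$. The trace lies in $(\tau-1)^{p-1}+p\ZZ[\tau]$, and $v(p)\ge(p-1)\eta$, so it raises values by at least $(p-1)\eta$.

Finally, $N(1+w)-1-N(w)$ is the trace of a sum of nonempty products of conjugates of $w$. Its value is thus at least $v(w)+(p-1)\eta>pv(w)$. So $n=N(1+w)$ works.
\end{proof}

\begin{proof}[Proof of theorem~\ref{thm:chain}]
Let the pairs be $(b;a)$ and $(b';a')$. If the symbol is zero, then $(b;a)\sim(1;a)\sim(1;a')\sim(b';a')$. Assume it is not.

If $v(a)\in p\Gamma$, lemma~\ref{lem:reduce} makes $b$ reduced, and \eqref{eq:moves} then gives $v(a)\notin p\Gamma$. Apply lemma~\ref{lem:reduce} once more, and do the same for $(b';a')$. Now $b$ and $b'$ are unramified if the symbol is tame, and both pairs are standard if it is wild.

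In the tame case $\langle v(a)\rangle=\langle v(a')\rangle$. In the wild case we arrange this by \eqref{eq:moves}, since $\Gamma/p\Gamma$ has at least three lines. By lemmas~\ref{lem:scale}(i) and~\ref{lem:reduce}, we may further assume that $v(a)\equiv v(a')$ modulo $p\Gamma$. In the tame case this forces $b=b'$ in $V$, and we are done.

In the wild case we may take $v(a/a'-1)>0$. Write $b'/b=1+g$, so that
\begin{equation}\label{eq:compare}
(1+g,a')=(b,a/a').
\end{equation}
Apply lemma~\ref{lem:reduce} to $(b'/b;a')$, which changes $(b';a')$ by a link. Then $v(g)>\ell(b)$ by lemma~\ref{lem:obstruct}(ii). Choose a chart adapted to $b$ in which $a\in B^\times$ and $g\in J=h_0\m$.

While $v(g)<T$, we increase $v(g)$ as follows. We keep $g\in J$, $a\in B^\times$ and $1-b\in hA^\times$, and we keep $(b;a)$ standard. The equality $b'=b(1+g)$ in $V$, and hence \eqref{eq:compare}, will persist.
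\begin{itemize}
\item Suppose $v(g)\in p\Gamma$. Take $c\in B^\times$ such that $c^p$ has the leading term of $g$, and divide $1+g$ by $(1+c)^p$. This element lies in $1+J$. Indeed $c^p\in J$, and $(pc/h_0)^p$ is a unit times $(\lambda^p/h_0)^{p-1}c^p/h_0\in\m$, so that $pc\in J$.
\item Suppose $v(g)\notin p\Gamma$. By lemma~\ref{lem:obstruct}(iii), $v(g)\notin\langle v(h)\rangle$. So $v(g)\in\langle v(s)\rangle$ for some $s=a\,\e_0(1-b)^j$. Take $n=1-c^ps^i\in1+J$, with $p\nmid i$, such that $n-1$ has the leading term of $g$. Replace $(b;a)$ by the equivalent pair $(b\,\e_1n;s)$, and $1+g$ by $\e_1((1+g)/n)$.
\end{itemize}
Since $v(g)$ stays in $S$, we reach $v(g)\ge T$. Then $b=b'$ in $V$ by lemma~\ref{lem:obstruct}(i).
\end{proof}

\section{Cyclicity in degree $p$}

A \textbf{global pair} is a pair for $L=F'$ and $G=\Gal(F'/F)$. Local $p$-th powers are open. So by weak approximation in $F'$ and the projectors $\e_0,\e_1$, there is a global pair with prescribed restrictions at any finite set of points. At irrational points we can do this without changing the global symbol.

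\begin{lemma}\label{lem:approx}
Let $s$ be a global pair and $Z$ a finite set of irrational points. For $z\in Z$, let $s_z$ be a pair over $F_z$ with the same local symbol as $s$. Then some global pair restricts to every $s_z$ and has the same symbol as $s$ in $\Br(F)$.
\end{lemma}

\begin{proof}
Use theorem~\ref{thm:chain}, and insert trivial links so that the chains have the same shape at all $z$. We may then assume that $s=(b;a)$ and each $s_z$ differ in one entry, the same for all $z$.

Suppose it is the first, and the quotient is $n_z$. Since $(n_z,a)=0$, the element $n_z$ is a norm from $(F'\otimes F_z)[a^{1/p}]$. By weak approximation, there is a norm $n$ from $F'[a^{1/p}]$ that equals $n_z$ modulo $p$-th powers for all $z$. Take $(b\,\e_1n;a)$. The other case is symmetric, with $\e_0$ in place of $\e_1$.
\end{proof}

\begin{lemma}\label{lem:hot}
A class $\alpha\in\Br(F)[p]$ has finitely many hot points. They are the divisorial points $v$ with $\ind\alpha_v=p^2$, and $\alpha_v$ is tame at each of them.
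\end{lemma}

\begin{proof}
The description follows from (B), corollary~\ref{cor:div}, and propositions~\ref{prop:limit} and~\ref{prop:irr}. The hot points form a closed set by (F), so it suffices to show that each of them, say $v$, is isolated in this set.

Take a regular model on which $v$ is the generic point of a regular component $C$ of the special fibre. The points of $\Xan$ centred on $C$ form an open neighbourhood of $v$. For a closed point $P\in C$, let $F_P$ be the fraction field of the henselized local ring. It is enough to arrange that $\alpha$ is cyclic over every $F_P$.

The decomposition $\alpha_v=\beta+\chi\cup\varpi$, with $\beta$ an Azumaya class, holds on an \'etale neighbourhood containing a copy of a dense open subset of $C$. At the points $P$ of that subset, $\beta$ dies over $F_P$, so $\alpha$ is cyclic there.

For each of the finitely many other $P$, compose $v$ with the valuation of the residue field defined by $P$. Over the henselization at this rank two valuation, $\alpha$ is cyclic by the remark before lemma~\ref{lem:glue}. By (E), it becomes cyclic over $F_P$ after blowing up $P$ on $C$ finitely many times.
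\end{proof}

\begin{theorem}\label{thm:main}
Let $X$ be any $p$-adic curve and $\alpha\in\Br(F)[p]$.
\begin{enumerate}[(i)]
\item The class $\alpha$ is $\ZZ/p$-cyclic if and only if $\ind\alpha_v\le p$ for every divisorial $v$. In particular, every division algebra of degree $p$ over $F$ is cyclic.
\item The class $\alpha$ is a sum of two $\ZZ/p$-cyclic classes.
\end{enumerate}
\end{theorem}

\begin{proof}
(i) Necessity is clear. Conversely, suppose that $\alpha$ has no hot points. By (F) and compactness, we can cover $\Xan$ by open sets $D_1,\dots,D_N$, whose boundaries are finite sets of irrational points, and choose global pairs $s_i$ whose symbol equals $\alpha$ at every point of $\overline D_i$.

Let $Z$ be the union of the boundaries. For each $z\in Z$ fix a pair $s_z$ with symbol $\alpha_z$. By lemma~\ref{lem:approx}, we may assume that $s_i$ restricts to $s_z$ for all $z\in Z\cap\overline D_i$.

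Put $O_i=D_i\smallsetminus(Z\cup\bigcup_{j<i}\overline D_j)$, and apply lemma~\ref{lem:glue} to both entries of the pairs $s_i$. We get a global pair whose symbol equals $\alpha$ at every point. By (C), its symbol is $\alpha$.

(ii) Let $v$ be hot, with $\alpha_v=\chi\cup\varpi+\beta$. The class $\beta$ comes from a global function field. So it is cyclic, and it is split by $F_vK_1$ for some finite unramified extension $K_1/K$. Choose global pairs $s=(b;a)$ and $s'=(b';a')$ with local symbols $\chi\cup\varpi$ and $\beta$.

By (F), there is an open $D_v\ni v$, with finite irrational boundary, such that at every point of $\overline D_v$ the two symbols add up to $\alpha$ and the second is tame. We take the sets $\overline D_v$ disjoint for distinct hot points.

At each boundary point, the two symbols have a common cyclic splitting field of degree $p$. This is clear if the first is zero. Otherwise it follows from lemma~\ref{lem:scale}(ii), after normalizing the first pair as in the proof of theorem~\ref{thm:chain}. By lemma~\ref{lem:approx}, we may therefore assume that $b=b'$ at all boundary points.

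Replace $s$ and $s'$ by $(b;aa')$ and $(b'/b;a')$. The sum of the symbols is unchanged, and the second now vanishes at the boundary. By lemma~\ref{lem:approx} again, we may assume that $s'=(1;1)$ there.

Use lemma~\ref{lem:glue} to glue the pairs $s'$ on the sets $D_v$ with $(1;1)$ elsewhere. This gives a cyclic class $\gamma$. At points of $\overline D_v$, the class $\alpha-\gamma$ is the symbol of $s$, and at all other points it equals $\alpha$. So it has no hot points, and it is cyclic by (i).
\end{proof}

\begin{theorem}\label{thm:index}
If $\alpha\in\Br(F)$ has $p$-power period, then $\ind\alpha=\ind\alpha_v$ for some $v$ that is a closed point or divisorial.
\end{theorem}

\begin{proof}
Let $v$ be a point that is not divisorial. Over $F_v$ and all its finite extensions, classes of period $p$ have index $p$, by lemma~\ref{lem:hot} applied to finite extensions of $F$. By induction on the period, $\ind\alpha_v=\per\alpha_v\le\per\alpha$. By (C), $\per\alpha$ is attained at a closed point. Now use (D).
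\end{proof}

\begin{corollary}\label{cor:nr}
Let $K^{\rm nr}$ be the maximal unramified extension of $K$. Over $FK^{\rm nr}$, every class of period $p$ is cyclic, and every $p$-primary class has index equal to its period.
\end{corollary}

\begin{proof}
A class of period $p$ is defined over a finite level. A further unramified extension of $K$ kills $\beta$ at each of its finitely many hot points, so theorem~\ref{thm:main}(i) applies. The same holds over finite extensions of $FK^{\rm nr}$, and the second assertion follows by induction on the period.
\end{proof}

\section{Curves with good reduction}

Let $X$ have genus $g$ and a smooth proper model $\XX$, with special fibre $C$. Let $\eta\in\Xan$ be the divisorial point defined by $C$. For a closed point $P\in C$, let $A_P$ be the henselized local ring of $\XX$. When $\zeta\in K$, we apply section~\ref{sec:discrete} with $x=\pi$.

\begin{lemma}\label{lem:good}
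Suppose $\zeta\in K$, and let $\alpha\in\Br(X)[p]$ have level $m$ at $\eta$. Then $\alpha\in W_0$ over each $A_P$, with the same level. If $m<T$, the leading form is $\pi^m\omega\wedge\dlog\pi$ for a nonzero regular differential $\omega$ on $C$. If $m=T$, then $\alpha_\eta=\chi\cup\pi$ with $\chi$ unramified on $C$.
\end{lemma}

\begin{proof}
By \cite[Theorem 1.4]{BK}, the group $H^2(A_P^{\rm sh}[1/p],\mu_p^{\otimes2})$ is generated by symbols of units of $A_P^{\rm sh}[1/p]$. So $\alpha\in W_0$ over a finite \'etale local extension $A'$ of $A_P$.

If its level $l$ over $A'$ is less than $T$, its leading form is invariant under $\Gal(A'/A_P)$. This form is then the leading form of an element of $W_l$ over $A_P$. That is clear if $p\nmid l$. If $p\mid l$, it follows from the vanishing of $H^1$ of the Galois group with coefficients in $(\bar A')^p$ or $(\bar A'^\times)^p$.

Subtracting such elements, we reach a class that is split by an \'etale extension of $A_P$. Such a class is a multiple of $(\psi,\pi)$. So $\alpha\in W_0$ over $A_P$.

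The remaining assertions follow by comparing over the henselization of $(A_P)_{(\pi)}$. In particular, if $m=T$, then in the decomposition (B) of $\alpha_\eta$ the class $\beta$ is locally trivial at every $P$, hence zero, and $\chi$ is unramified at every $P$.
\end{proof}

\begin{theorem}\label{thm:good}
Suppose that $X$ has good reduction, $p\ge2g$ and $p^2\nmid n$. Then every class in $\Br(X)[n]$ is $\ZZ/n$-cyclic.
\end{theorem}

\begin{proof}
Cyclic classes of coprime degrees combine into one, and the case $p\nmid n$ is in \cite{Ten}. So let $n=p$. By theorem~\ref{thm:main}(i), we must show that $\ind\alpha_v\le p$ for all divisorial $v$. For this we may assume $\zeta\in K$.

At $\eta$, use lemma~\ref{lem:good} and corollary~\ref{cor:div}. Every other $v$ is centred at some $P$, so that $F_v\supset A_P$. Over $A_P$, either $\alpha$ is a multiple of $(\psi,\pi)$, or $\nu(\alpha)=\operatorname{ord}_P\omega\le2g-2\le p-2$. In the latter case proposition~\ref{prop:small} applies.
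\end{proof}

We now show that both hypotheses are needed. The first proof uses a simple case of the relation between Swan conductors and evaluation at points, studied by Bright and Newton \cite{BN}.

\begin{theorem}\label{thm:sharp1}
Let $p<2g$. Suppose that $K$ contains $\zeta$ and is ramified over $\QQ_p$. Then there is a curve $X/K$ of genus $g$ with good reduction, and a class in $\Br(X)$ of period $p$ and index $p^2$.
\end{theorem}

\begin{proof}
Choose a curve of genus $g$ over $\FF_p$ having a regular differential $\omega_0$ with a zero of order exactly $p-1$ at a rational point $P_0$. For odd $p$, take $w^2=f(t)$ with $f$ separable of degree $2g+1$; the orders $0,2,\dots,2g-2$ all occur at infinity. For $p=2$, take $w^2+w=t^{2g+1}$ and $\omega_0=t\,dt$. Lift the curve to $\ZZ_p$, and let $\XX$ be its base change to $R$.

We first find a class with leading form $\pi^{T-1}\omega_0\wedge\dlog\pi$. As $K$ is ramified, $\XX\otimes R/\pi^2$ is the constant deformation of $C$. So its Picard group is $\Pic(C)\oplus H^1(C,\cO)$. Since $\Pic(X)=\Pic(\XX)$, each character $\phi$ of $H^1(C,\cO)$ defines a class $\alpha_\phi\in\Br(X)[p]$, by (C).

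Let $R_P\subset A_P$ be the unramified extension of $R$ with residue field $k(P)$. For $c\in\pi R_P$, let $Q_c$ be the closed point of $X$ given by $y=c$. Suppose that $\alpha_\phi$ has level $m\le T-2$. Choose $P$ with $\omega(P)\ne0$, and take $c=\pi^{T-m}c'$ with $c'\in R_P$. By \eqref{eq:normal} and \eqref{eq:st},
\[
\alpha_\phi(Q_c)-\alpha_\phi(Q_0)=i\,(1+\pi^Tuc',\pi)
\]
for an integer $i$ prime to $p$ and a unit $u$. This is nonzero for suitable $c'$. But $Q_c$ and $Q_0$ agree modulo $\pi^2$, a contradiction. So $\alpha_\phi\in W_{T-1}$, and we may write its image under $\Theta$ as $\pi^{T-1}\omega_\phi\wedge\dlog\pi$.

If $\omega_\phi=0$, the level is $T$, so $\alpha_\phi(Q_c)=\alpha_\phi(Q_0)$ for all $P$ and $c$. The divisors $Q_c-Q_0$ give all principal parts with a simple pole, and these generate $H^1(C,\cO)$. Hence $\phi=0$. Thus $\phi\mapsto\omega_\phi\in H^0(C,\Omega^1)$ is an injective homomorphism between groups of the same order. So some $\phi$ has $\omega_\phi=\omega_0$.

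Add to this $\alpha_\phi$ a suitable class from $\Br(K)[p]$. By \eqref{eq:normal}, we get a class $\alpha$ such that over $A_{P_0}$
\[
\alpha=(1+f,1+y)+(\psi,\pi),\qquad f=\pi^{T-1}y^{p-1}u,\quad u\in A_{P_0}^\times .
\]
Let $v$ be the monomial valuation with $v(y)=1$ and $v(\pi)=p$. Its residue field is $k(z)$, where $z=y^p/\pi$. By \eqref{eq:st}, the first term equals $(1+fy/(1+y),-y(1+f))$. Over $F_v$ this is $\chi\cup y$, where $\chi$ is unramified with residual equation $w^p-w=cz$ for some $c\in k^\times$. The second term is $-(\psi,z)$.

The place $z=0$ splits in $\chi$, and $(\psi,z)$ has nonzero invariant there. So $\ind\alpha_v=p^2$ by (B). Finally, $\ind\alpha\le p^2$ by theorem~\ref{thm:main}(ii).
\end{proof}

\begin{theorem}\label{thm:sharp2}
Let $p$ be odd, and let $X/\QQ_p$ have good reduction and genus $g$, with $2\le2g\le p$. Suppose that $p\nmid|\Pic^0(C)|$; for example, let $X$ be an elliptic curve with supersingular reduction. Then, whenever $p^2\mid n$, some class in $\Br(X)[n]$ is not $\ZZ/n$-cyclic.
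\end{theorem}

\begin{proof}
We may assume $n=p^r$ with $r\ge2$. The group $\Pic^0(X)$ is the product of $\ZZ_p^g$ and a finite group of order prime to $p$. By (C), the $p$-primary part of $\Br(X)$ is $(\QQ_p/\ZZ_p)^{g+1}$. Choose $\alpha$ of order $p^r$ such that $\gamma=p^{r-1}\alpha$ does not come from $\Br(\QQ_p)$.

Extend scalars to $\QQ_p(\zeta)$, with uniformizer $\lambda$, so that $T=p$. The class $\gamma$ remains nonconstant. Suppose it had level $T$. Then the character $\chi$ of lemma~\ref{lem:good} would be constant, by class field theory for $C$. So $\gamma$ would agree with one constant class over every $A_P$, contradicting (C).

The group $G=\FF_p^\times$ acts on $\Omega^2_m$ through $\varepsilon^m$, and $\e_1$ fixes the leading form. Hence the level is $1$, and the leading form is $\lambda\,\omega\wedge\dlog\lambda$ with $\omega\ne0$ regular.

Suppose that $\alpha=\theta\cup a$ with $\theta\in H^1(F,\ZZ/p^r)$. Let $b\in V_1$ represent $p^{r-1}\theta$ over $F_\eta(\zeta)$, so that $\gamma=(b,a)$. Since $G$ acts trivially on $U_0/U_1$ modulo $p$-th powers, we may take $b=1+\lambda f\in U_1$.

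The character $p^{r-1}\theta$ lifts to $\ZZ/p^2$, so $(b,\zeta)=0$. The image of $(b,\zeta)\in W_2$ under $\Theta$ is $\lambda^2d\bar f\wedge\dlog\lambda$. Hence $\bar f=c^p$ for some $c\in\FF_p(C)$. Computing the leading form of $(b,a)$, we find that $\omega=c^p\dlog u$ for some $u\in\FF_p(C)^\times$.

The Cartier operator sends $\omega$ to $c\,\dlog u$, which is therefore regular. So $c^{p-1}$ is a quotient of two regular differentials, and has degree at most $2g-2<p-1$. Hence $c$ is constant, and $\dlog u$ is regular and nonzero. Then $\frac1p\operatorname{div}(u)$ has order $p$ in $\Pic^0(C)$, a contradiction.
\end{proof}

\section{Indecomposable division algebras}

In this section $X$ is again arbitrary.

\begin{lemma}\label{lem:wildbound}
Let $v$ be divisorial, $n=p^r$ and $\alpha\in\Br(F_v)[n]$. Then $\ind\alpha\le n^2$, and $\ind\alpha\le n^2/p$ if $\alpha$ is wild.
\end{lemma}

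\begin{proof}
Over every finite extension of $F_v$, classes of period $p$ have index at most $p^2$, by (B) and corollary~\ref{cor:div}. The first bound follows by induction.

If $\alpha$ is wild, let $j\ge1$ be minimal such that $p^j\alpha$ is tame. By (B), an unramified extension of degree at most $(n/p^j)^2$ splits $p^j\alpha$. Over it, $p^{j-1}\alpha$ is wild of period $p$, so a further extension of degree $p$ splits it. The class that remains has index at most $p^{2j-2}$. The product of the three bounds is $n^2/p$.
\end{proof}

\begin{theorem}\label{thm:indec}
Let $r\ge1$. There is an indecomposable division algebra over $F$ of period $p^r$ and index $p^s$ if and only if $r\le s\le2r-1$. In this range it can be chosen $\ZZ/p^s$-cyclic.
\end{theorem}

\begin{proof}
\emph{Existence.} As in \cite{BMT} and \cite{Ten}, we use the standard criterion that $\ind(p\alpha)=\frac1p\ind\alpha$ implies indecomposability. It follows from the inequality $\ind(p\beta)\le\frac1p\ind\beta$ for nonzero $p$-primary $\beta$.

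Some closed point of $X$ has residue field containing $\mu_{p^s}$. By (F), there is a divisorial $v$ with $\mu_{p^s}\subset F_v$. Let $\kappa$ be its residue field, and let $\theta_v$ be the unramified character of order $p^s$ given by the constant field extension of $\kappa$.

Choose two places of $\kappa$ at which $\theta_v$ has local order $p^r$. Let $\beta\in\Br(\kappa)$ have invariants $\pm1/p^r$ at these places and $0$ elsewhere. Then $\beta=\theta_v\cup u$ for a unit $u$. Put $\chi=p^{s-r}\theta_v$ and
\[
\alpha_v=\beta+\chi\cup\varpi=\theta_v\cup c_v,\qquad c_v=u\,\varpi^{p^{s-r}} .
\]
This class has period $p^r$. At the two places, $p\chi$ has local order $p^{2r-s-1}$; here we use $s\le2r-1$. So (B) gives $\ind(p\alpha_v)=p^{r-1}p^{s-r}=p^{s-1}$.

The point $v$ splits completely in $F(\mu_{p^s})$. By Kummer theory and weak approximation, this field has a $\ZZ/p^s$-valued character equal to $\theta_v$ at one place above $v$ and trivial at the others. Its corestriction $\theta\in H^1(F,\ZZ/p^s)$ restricts to $\theta_v$.

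Let $E/F$ be the extension defined by $p^r\theta$. As $p^r\alpha_v=0$, the element $c_v$ is a norm from $E\otimes F_v$. Choose a norm $c$ from $E$ that equals $c_v$ modulo $F_v^{\times p^s}$, and put $\alpha=\theta\cup c$. Then $\alpha$ restricts to $\alpha_v$, $p^r\alpha=0$ and $\ind\alpha\le p^s$. Therefore $\per\alpha=p^r$, $\ind(p\alpha)=p^{s-1}$ and $\ind\alpha=p^s$, as required.

\emph{Necessity.} Put $n=p^r$. We always have $r\le s\le2r$, by \cite{PS} or by theorem~\ref{thm:main}(ii). So let $\alpha$ have period $n$ and index $n^2$. It suffices to find a cyclic class $\gamma$ with $\ind(\alpha-\gamma)\le n^2/p$. For then, by counting degrees, the division algebra of $\alpha$ is the tensor product of those of $\gamma$ and $\alpha-\gamma$, and both are nontrivial.

For $r=1$ this is theorem~\ref{thm:main}(ii). Let $r\ge2$, and let $H$ be the finite set of hot points of $(n/p)\alpha$. By corollary~\ref{cor:div} and weak approximation, there is a cyclic class $\gamma$ such that $\alpha_v-\gamma_v$ is wild for all $v\in H$. Indeed, take $\gamma_v=0$ if $\alpha_v$ is wild, and $\gamma_v$ wild otherwise.

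By lemma~\ref{lem:wildbound}, $\ind(\alpha-\gamma)_v\le n^2/p$ for $v\in H$. At any other divisorial point, $(n/p)(\alpha-\gamma)=(n/p)\alpha$ has index at most $p$. So $\ind(\alpha-\gamma)_v\le p\,(n/p)^2=n^2/p$ there too. At closed points the index is at most $n$. Theorem~\ref{thm:index} finishes the proof.
\end{proof}

\end{document}
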